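\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{example}[theorem]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\CC}{\mathbb C}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\newcommand{\ve}{\mathbf e}
\newcommand{\vg}{\mathbf g}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\title{Generic rank and generic uniqueness of the Canonical Polyadic
Decomposition for all but finitely many third-order formats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A parameter count predicts that a generic complex $I\times J\times K$ tensor has rank $\lceil R^*\rceil$, where $R^*=IJK/(I+J+K-2)$, and that the Canonical Polyadic Decomposition (CPD) is generically unique for smaller ranks. Abo, Ottaviani, and Peterson conjectured a list of the cases in which the count fails. We prove their conjecture, and Friedland's formula for the generic rank, for all but finitely many third-order formats. The proportions are arbitrary: one dimension may equal $3$, and one may be close to the product of the other two. For all but finitely many balanced formats we obtain generic uniqueness for every $R\le R^*-1$. When $R^*$ is an integer and the largest dimension is at most a fixed small fraction of the product of the other two, we also prove that uniqueness fails at $R=R^*$, as conjectured by Hauenstein, Oeding, Ottaviani, and Sommese. The proofs let the rank-$1$ terms collide on an elliptic curve and use vector bundles on that curve.
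\end{abstract}

\begin{keywords}
Canonical Polyadic Decomposition, generic rank, generic uniqueness, Segre variety, secant variety, vector bundle, elliptic curve
\end{keywords}

\begin{AMS}
15A69, 14N07, 14H60
\end{AMS}

\section{Introduction}
\subsection{Problem statement}
Let $A$, $B$, $C$ be complex vector spaces of dimensions $3\le I\le J\le K$. A \emph{polyadic decomposition} of $\mathcal T\in A\otimes B\otimes C$ is an expression
\begin{equation}\label{pd}
\mathcal T=\sum_{r=1}^R\va_r\otimes\vb_r\otimes\vc_r .
\end{equation}
The least possible $R$ is the \emph{rank} of $\mathcal T$, and a decomposition of that length is a \emph{Canonical Polyadic Decomposition} (CPD). It is \emph{unique} if $\mathcal T$ determines the set of its terms.

\begin{definition}
The CPD of rank $R$ is \emph{generically unique} if \eqref{pd} is the unique CPD of its sum for all vectors $\va_r,\vb_r,\vc_r$ outside a set of Lebesgue measure zero.
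\end{definition}

A rank-$1$ term has $e:=I+J+K-2$ parameters. Hence the closure $\sigma_R$ of the set of tensors \eqref{pd} satisfies
\begin{equation}\label{expected}
\dim\sigma_R\le\min(Re,\,IJK).
\end{equation}

\begin{definition}
The quadruple $(I,J,K;R)$ is \emph{defective} if \eqref{expected} is strict. We put $R^*:=IJK/e$ and call the format $I\times J\times K$ \emph{perfect} if $R^*$ is an integer.
\end{definition}

The \emph{generic rank}, that is, the least $R$ for which $\sigma_R$ is the whole space, is at least $R^*$. Generic uniqueness is impossible for $R>R^*$. We ask whether these two bounds are attained.

\subsection{Literature overview}
\subsubsection{Dimension and generic rank}
Two infinite families of defective quadruples are known \cite{AOP,CGG,Strassen}:
\begin{align}
&(I-1)(J-1)+1<R<\min(K,IJ);\tag{D1}\\
&I=3,\quad J=K\text{ odd},\quad R=(3J-1)/2.\tag{D2}
\end{align}
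For third-order tensors, the conjecture of Abo, Ottaviani, and Peterson \cite{AOP} says that $(3,4,4;5)$ is the only other defective quadruple. It implies the formula for the generic rank conjectured by Friedland \cite{Friedland}. The conjecture has been established for particular families of formats, of which we use two.

\begin{theorem}\label{classical}
{\rm(i)} \cite[\S4]{Strassen} For even $J$, no $(3,J,J;R)$ is defective. In case {\rm(D2)}, $\sigma_R$ is a hypersurface.
{\rm(ii)} \cite[Theorem 4.4]{Lickteig} For $J\ge4$, no $(J,J,J;R)$ is defective.
\end{theorem}

Results for arbitrary formats leave open an interval of ranks around $R^*$ whose length grows linearly with the dimensions \cite{Lickteig,Strassen,BC}. For instance, Taveira Blomenhofer and Casarotti \cite{BC} exclude defectivity for $|R-R^*|\ge e$.

\subsubsection{Generic uniqueness}
Kruskal's theorem \cite{Kruskal} gives generic uniqueness up to a rank that is linear in the dimensions. Domanov and De Lathauwer \cite{DD} relaxed his condition by means of compound matrices, and compared their generic bounds with those coming from algebraic geometry \cite{CO,Strassen}. Bocci, Chiantini, and Ottaviani \cite{BCO} extended Strassen's bound $R\le R^*-K$ to all \emph{balanced} formats, meaning $K\le(I-1)(J-1)$, and settled the unbalanced ones. A computer verification for $IJK\le15000$ \cite{COV} supports the expectation that, in balanced formats, generic uniqueness holds for $R<R^*$ with three exceptions. Massarenti and Mella reduced most of this question to one about dimensions. For tensors their theorem reads as follows.

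\begin{theorem}\label{MM}\cite[Theorem 1.5]{MM}
If $R+1\le R^*$ and $(I,J,K;R+1)$ is not defective, then the CPD of rank $R$ is generically unique.
\end{theorem}

At $R=R^*$ the opposite behaviour is expected. Hauenstein, Oeding, Ottaviani, and Sommese \cite[Conjecture 1.3]{HOOS} conjecture that $3\times4\times5$ is the only perfect format with $I\ge3$ in which the CPD of rank $R^*$ is generically unique. The analogue for symmetric tensors is a theorem of Galuppi and Mella \cite{GM}.

\subsection{Results and organization}
Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $J_0$ such that, for $3\le I\le J\le K$ and $J\ge J_0$, the quadruple $(I,J,K;R)$ is defective if and only if {\rm(D1)} or {\rm(D2)} holds.
\end{theorem}

For $K\ge IJ$ the same conclusion is elementary (Lemma \ref{slices}), and only finitely many formats have $J<J_0$ and $K<IJ$. Thus the conjecture of \cite{AOP} holds for all but finitely many third-order formats.

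\begin{corollary}\label{unique}
Let the format be balanced and let $J\ge J_0$.
\begin{romannum}
\item The generic rank is $\lceil R^*\rceil$, unless $I=3$ and $J=K$ is odd.
\item The CPD of rank $R$ is generically unique for every $R\le R^*-1$, both for complex and for real factor vectors.
\end{romannum}
\end{corollary}

\begin{theorem}\label{perfect}
There is an absolute constant $C_0$ such that, in every perfect format with $K\le IJ/C_0$, a generic complex tensor has rank $R^*$ and at least two CPDs. In these formats the CPD of rank $R$ is generically unique if and only if $R<R^*$.
\end{theorem}

We do not compute $J_0$ or $C_0$. We also do not decide uniqueness at the single rank $\lfloor R^*\rfloor$ when the format is not perfect.

In \S\ref{sec:elem} we recall two elementary reductions. One is the splitting of a format into smaller ones \cite{AOP,Lickteig,Strassen}, which loses dimensions by rounding unless the numbers happen to fit. To avoid this loss we place the vectors $\va_r$ on an elliptic curve. There, homomorphisms between semistable bundles have the expected dimension whatever the ranks and degrees (\S\ref{sec:bundles}). In \S\ref{sec:collide} we let the terms collide in groups, and show that the limit is described by general bundles and general maps between them. In \S\ref{sec:conditions} we derive three explicit sufficient conditions for nondefectivity. In \S\ref{sec:proof} we show that they cover all large formats. Corollary \ref{unique} and Theorem \ref{perfect} are proved in \S\ref{sec:unique}.

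Several ingredients have precedents. Collisions of double points are the main tool of \cite{GM}, and modifications of bundles on curves are used for interpolation problems in \cite{ALY}. Counting homomorphisms between general objects according to their kernels and images goes back to Hirschowitz (see \cite{RT}) and Schofield \cite{Schofield}.

\section{Elementary reductions}\label{sec:elem}
In \S\S\ref{sec:elem}--\ref{sec:conditions} the dimensions need not be ordered. A \emph{system} $(I,J,K;s,s_A,s_C)$ is a collection of subspaces of $A\otimes B\otimes C$, each defined by its own general vectors. It consists of $s$ tangent spaces
\[
A\otimes\vb\otimes\vc+\va\otimes B\otimes\vc+\va\otimes\vb\otimes C,
\]
$s_A$ spaces $A\otimes\vb\otimes\vc$, and $s_C$ spaces $\va\otimes\vb\otimes C$. Let $\cN$ be the space of trilinear forms vanishing on all of them. The \emph{slack} of the system is
\[
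\rho:=IJK-se-s_AI-s_CK .
\]
Always $\dim\cN\ge\max(\rho,0)$, and we call the system \emph{regular} if equality holds. By Terracini's lemma, $(I,J,K;R)$ is nondefective if and only if $(I,J,K;R,0,0)$ is regular. If $\rho\ge0$, this means that the tangent spaces are independent, which remains true when $R$ decreases or a dimension increases. If $\rho\le0$, it means that they span, which remains true when $R$ increases or a dimension decreases.

Suppose that $s_A=0$ and $r:=s+s_C\le IJ$. Put
\begin{equation}\label{wt}
w:=IJ-r,\qquad t:=w-(I+J-2)=(I-1)(J-1)+1-r .
\end{equation}
Let $\cW$ be the space of bilinear forms on $A\times B$ that vanish at the $r$ pairs $(\va_j,\vb_j)$. For $j\le s$ let $\cW_j\subset\cW$ consist of the forms $\psi$ with $\psi(\va_j,\cdot)=0$ and $\psi(\cdot,\vb_j)=0$. General points impose independent conditions, so $\dim\cW=w$ and $\dim\cW_j=\max(t,0)$.

\begin{lemma}\label{slices}
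If $s\le K$, then $\dim\cN=s\max(t,0)+(K-s)w$. If $s\ge K$, then $\cN$ is isomorphic to the kernel of
\begin{equation}\label{gale}
\Phi:\bigoplus_{j\le s}\cW_j\to\CC^{s-K}\otimes\cW,\qquad(\psi_j)\mapsto\sum_j\vg_j\otimes\psi_j,
\end{equation}
where the $\vg_j$ are general. In particular, if $R\le K$ or $R>(I-1)(J-1)$, then $(I,J,K;R)$ is defective exactly in case {\rm(D1)}.
\end{lemma}
\begin{proof}
An element of $\cN$ is a linear map $C\to\cW$ that sends each $\vc_j$ into $\cW_j$. For $s\le K$ the $\vc_j$ are independent. For $s\ge K$ their images determine the map and must satisfy the $s-K$ relations among the $\vc_j$. The last assertion follows because $\rho=st+(K-s)w$.
\end{proof}

\begin{lemma}\label{split}\cite{AOP}
Let $K=\sum K_i$ and $R=\sum s_i$. Suppose that the systems $(I,J,K_i;s_i,0,R-s_i)$ are regular, and that their slacks are all nonnegative or all nonpositive. Then $(I,J,K;R)$ is not defective.
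\end{lemma}
\begin{proof}
Write $C=\bigoplus C_i$ with $\dim C_i=K_i$ and choose $s_i$ of the vectors $\vc_r$ in $C_i$. Then $\cN$ becomes the direct sum of the spaces $\cN$ of the smaller systems.
\end{proof}

\section{Vector bundles on an elliptic curve}\label{sec:bundles}
Let $X$ be an elliptic curve. We use the following standard facts \cite{Atiyah,Tu}. For coherent sheaves, $\Ext^1(U,V)=\Hom(V,U)^*$ and
\[
\chi(U,V):=\hom(U,V)-\hom(V,U)=\rk U\deg V-\rk V\deg U ,
\]
where $\hom=\dim\Hom$. The \emph{class} $[U]$ of a sheaf is the pair formed by its rank and degree, and its \emph{slopes} are those of its Harder--Narasimhan filtration. If $U$ and $V$ are semistable, then $\Hom(U,V)=0$ when $U$ has the larger slope. For equal slopes this holds after twisting one of them by a general line bundle of degree $0$.

Bundles of given rank and determinant form an irreducible stack. A \emph{general bundle} is a general point of such a stack; it is semistable. A \emph{general extension} $0\to\cS\to E\to\bar E\to0$, with $\cS$ fixed, is one in which both the bundle $\bar E$ and the extension class are general.

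For a bundle $V$, let $V_+$ be the Harder--Narasimhan subbundle with nonnegative slopes. Let $G$ be semistable of positive degree and let $U=U_+$ be a subsheaf of $G$. Write $[U]=x[G]+\omega[\cO]$. Then $0\le x\le1$, and $\omega$ is at least the rank of the part of $U$ of slope $0$. Hence, for distinct line bundles $O_l$ of degree $0$,
\begin{equation}\label{sections}
\hom(O_l,U)=x\deg G+i_l,\qquad i_l\ge0,\qquad\sum_l i_l\le\omega .
\end{equation}

\begin{lemma}\label{count}
Let $F$ and $Y$ be general bundles. Consider pairs $(\beta,U)$, where $0\ne\beta\in\Hom(F,Y)$ and $0\ne U\subset\ker\beta$, for which $U$, $N=\ker\beta/U$, $P=\operatorname{im}\beta$, and $Q=\operatorname{coker}\beta$ have prescribed classes. These pairs form a family of dimension at most
\[
\chi(F,Y)+\chi(U,F)-\chi(U,Y)-\chi(N,Q).
\]
If $N$ is required to have a direct summand $\Lambda^{\oplus j}$, where $\Lambda$ is a given line bundle, the bound drops by $j^2+j\chi(N,\Lambda)$.
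\end{lemma}
\begin{proof}
The stack of sheaves of a given class has dimension $0$. The stack of all data $(U\subset\ker\beta\subset F,\ P\subset Y)$, with $F$ and $Y$ varying, is built from the stack of quadruples $(U,N,P,Q)$ by three successive extensions. It therefore has dimension $\chi(U,N)+\chi(\ker\beta,P)+\chi(P,Q)$ (see, e.g., \cite[\S3]{GHS}), which equals the stated number. Twisting $U$ and $P$ moves $(\det F,\det Y)$ transitively, so fixing the two determinants lowers this dimension by $2$. The pairs $(F,Y)$ with fixed determinants form a stack of dimension $-2$, and the bound follows for the general fibre.

If $N=\Lambda^{\oplus j}\oplus N_1$, then $\dim\operatorname{Aut}N\ge\dim\operatorname{Aut}N_1+j^2+j\chi(N,\Lambda)$. So such sheaves form a stack of dimension at most $-j^2-j\chi(N,\Lambda)$.
\end{proof}

\begin{lemma}\label{pairs}
Let $\cS=\bigoplus O_l^{\oplus k_l}$, where the $O_l$ are distinct line bundles of the same degree. Consider extensions $0\to\cS\to E\to\bar E\to0$ with $\rk\bar E\ge1$ and $\chi(O_l,\bar E)\ge k_l\ge1$ for all $l$. Then a general extension is the same as a general bundle $E$ with a general homomorphism $\cS\to E$.
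\end{lemma}
\begin{proof}
For a general extension, $\Hom(\bar E,O_l)=0$ and the $k_l$ components of the class in $\Ext^1(\bar E,O_l)$ are independent. Hence $\Ext^1(\cS,E)=\Hom(E,\cS)^*=0$. Near this point, the irreducible stack of extensions is thus an open part of the vector bundle with fibres $\Hom(\cS,E)$ over the stack of bundles $E$.
\end{proof}

\section{Collision of rank-1 terms}\label{sec:collide}
\subsection{Clusters}
Let $L$ be a general line bundle of degree $I\ge3$ on $X$ and identify $A^*$ with $H^0(L)$. A trilinear form is then a pairing $(B\otimes\cO)\otimes(C\otimes\cO)\to L$. A \emph{lattice} in $B$ is a locally free sheaf of rational $B$-valued functions that contains $B\otimes\cO$. For lattices $\cE$ in $B$ and $\cE'$ in $C$, and a subspace $V\subset B\otimes C$, let $\cN(\cE,\cE',V)$ be the space of pairings that are regular on $\cE\otimes\cE'$ and vanish on $V$. Its dimension is upper semicontinuous when the degrees of the lattices and $\dim V$ are fixed.

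Specialize the vectors $\va$ of a system to evaluations at distinct points of $X$. We write $z$ for a local parameter at the point under discussion. Then $\cN$ becomes a space $\cN(\cE,\cE',V)$. A tangent space contributes the generator $\vb/z$ to $\cE$, the generator $\vc/z$ to $\cE'$, and $\vb\otimes\vc$ to $V$. A space $\va\otimes\vb\otimes C$ contributes only to $\cE$, and a space $A\otimes\vb\otimes\vc$ only to $V$. We now describe limits of these data.

A \emph{cluster} $l$ of \emph{height} $k$ and \emph{width} $m$ at a point $p_l\in X$ involves subspaces $B_l\subset B$ and $C_l\subset C$ of dimensions $k$ and $m$. It contributes $B_l\otimes C_l$ to $V$. With $\widehat B=B\otimes\cO+z^{-1}B_l$ and $\widehat C=C\otimes\cO+z^{-1}C_l$, the lattices at $p_l$ are
\[
\cE=\widehat B+\sum_{i=1}^{\nu}\cO\,z^{-\ell}\vu_i,\qquad
\cE'=\widehat C+\sum_{i=1}^{\nu'}\cO\,z^{-\ell'}\vu'_i,
\]
where the germs $\vu_i\in\widehat B$ and $\vu_i'\in\widehat C$ are general. There are two types:
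\begin{align*}
\text{type 1:}&\quad(\nu,\ell)=(k,\,m-1),&&(\nu',\ell')=(1,\,m(k-1));\\
\text{type 2:}&\quad(\nu,\ell)=(1,\,k(m-1)),&&(\nu',\ell')=(m,\,k-1).
\end{align*}
We put $\nu=0$ if $\ell=0$, and likewise for $\nu'$. We require $k+\nu\le J$ and $m+\nu'\le K$, so that the cluster adds $km$ to the degree of each lattice. A \emph{single column} is a cluster of type 1 and width $1$. A \emph{free column} of height $k$ contributes a space $B_l\otimes C_l$ with $\dim B_l=k$ and $\dim C_l=1$ to $V$, and nothing to the lattices. We put $O_l=\cO(p_l)$ for a cluster and $O_l=\cO$ for a free column.

An \emph{arrangement} for a system consists of clusters with $\sum k_lm_l=s$, free columns of total height $s_A$, and $s_C$ further generators $\vb/z$ of $\cE$. All points and vectors are general.

\begin{lemma}\label{limit}
If the $C_l$ are independent, then $\dim\cN\le\dim\cN(\cE,\cE',V)$.
\end{lemma}
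\begin{proof}
A free column is a specialization of $k$ spaces $A\otimes\vb\otimes\vc$. By symmetry, it remains to obtain a cluster of type 1 from $km$ tangent spaces. Write $\vu_i=\vb_i(z)/z$ and $\vu_1'=(\vc_1+\dots+\vc_m)/z+\vv(z)$, where $\vv$ is regular, the $\vb_i(0)$ are a basis of $B_l$, and the $\vc_j$ are a basis of $C_l$. For distinct small $\tau_1,\dots,\tau_m$ put $\vu=\sum_j\vc_j/(z-\tau_j)+\vv$. For $i\le k$ and $j\le m$ take the term given by a point $z_{ij}$ near $\tau_j$, the vector $\vb_i(\tau_j)$, and the value of $(z-\tau_j)\vu$ at $z_{ij}$.

Let $z_{ij}\to\tau_j$. In the limit, $V$ is spanned by the $\vb_i(\tau_j)\otimes\vc_j$, the lattice $\cE$ is generated over $B\otimes\cO$ by the $\vb_i(z)/\prod_j(z-\tau_j)$, and $\cE'$ is generated over $C\otimes\cO$ by the $\vc_j/(z-\tau_j)$ and $\vu/\prod_j(z-\tau_j)^{k-1}$. Now let all $\tau_j\to0$. The generators converge to those of the cluster, and the degrees and $\dim V$ stay constant.
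\end{proof}

\subsection{Generality of the limit}
Let $S$ be a set of clusters and free columns whose spaces $B_l$ are independent. Let $\pi:B\to\bar B$ be the quotient by their sum, and put $\bar J=\dim\bar B$ and $\cS=\bigoplus_{l\in S}B_l\otimes O_l$.

\begin{lemma}\label{general}
Suppose that $\bar J\ge1$, that $\nu_l\le\bar J$ for the clusters in $S$, and that $k_l\le\bar J$ for the other clusters. Let $\ell_{\rm tot}$ be the sum of the $\ell_l$ over all clusters with $\nu_l=1$. Then $\cS$ is a subbundle of $\cE$, and the extension $0\to\cS\to\cE\to\bar\cE\to0$ is general in each of the following cases:
\begin{itemize}
\item[\rm(a)] $S$ contains no free column, and $\ell_{\rm tot}\ge\bar J+1$;
\item[\rm(b)] $S$ contains no free column and, for some $k\le\bar J/2$, the sum of the $\ell_l$ over $l\in S$ with $\nu_l=k$, plus the number of single columns of height $k$ outside $S$, is at least $\lceil\bar J/k\rceil+6$ (for $k=2$ one may add $\lfloor s_C/2\rfloor$ to this count);
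\item[\rm(c)] $\bar J\ge2$ and $\ell_{\rm tot}\ge4J$.
\end{itemize}
The same holds with the roles of $B$ and $C$ exchanged.
\end{lemma}
\begin{proof}
At $p_l$ with $l\in S$, the $\pi\vu_i$ have independent values. At any other $p_l$, the sections of $\cE$ with at most a simple pole have polar part in $B_l$, and $\pi$ is injective on $B_l$. The $s_C$ further points behave like single columns of height $1$. So $\cS$ is a subbundle.

The stack of extensions is smooth with tangent space $\Ext^1(\bar\cE,\cE)=\Hom(\cE,\bar\cE)^*$. The deformations with fixed determinant are those orthogonal to $\pi$. It suffices to show that any $\psi\in\Hom(\cE,\bar\cE)$ orthogonal to the deformations of the arrangement is a multiple of $\pi$.

Put $T=\cS+B\otimes\cO$. At each point of the arrangement, we may move $\cE$ by a local automorphism of $T$ that is the identity on $\cS$; this preserves the form of the lattice. The infinitesimal automorphisms are the germs $\gamma:\bar B\otimes\cO\to T$, and the pairing with $\psi$ is the residue of $\operatorname{tr}(\psi\gamma)$. Hence $\psi(T)\subset\bar B\otimes\cO$ everywhere. So $\psi$ is a constant map $B\to\bar B$, and it kills $B_l$ for every cluster $l\in S$.

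In cases (a) and (b), $\psi$ is thus an endomorphism of $\bar B$. It preserves general jets of $k$-dimensional subspaces of the stated total length, with $k=1$ in (a). Here a subspace is a jet of length $1$, and two invariant lines span an invariant plane. We must show that $\psi$ is scalar. By semicontinuity we may merge the jets into one, and then one example suffices.

Write $\bar B$ as a sum of $k$ spaces of nearly equal dimensions. Let $\mathcal U(z)$ be spanned by the $k$ curves $(1,z,z^2,\dots)$ in these spaces. This is a subbundle of the trivial bundle on $\mathbb P^1$ with quotient $\cO(1)^{\bar J-k}$, and every map from $\mathcal U$ to the quotient has degree at most $\lceil\bar J/k\rceil$. So if $\psi$ preserves the jet of $\mathcal U$ of length $\lceil\bar J/k\rceil+1$, it preserves $\mathcal U$. For $k=1$ this makes $\psi$ scalar, which proves (a).

For (b), put $h=\lceil\bar J/k\rceil+2\ge4$. Perturb $\mathcal U$ by the map $z^h\iota(1+z^2\mathbf P+z^3\mathbf Q)$ into the quotient, where $\iota$ is a constant injection and $\mathbf P,\mathbf Q$ are general $k\times k$ matrices. Let $\psi$ preserve the perturbed jet of length $h+4$. It acts on $\mathcal U$ by a matrix $\psi_0+z\psi_1$ and on the quotient by a constant matrix $\psi''$, and
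\[
\psi''\iota(1+z^2\mathbf P+z^3\mathbf Q)\equiv\iota(1+z^2\mathbf P+z^3\mathbf Q)(\psi_0+z\psi_1)\pmod{z^4}.
\]
Hence $\psi_1=0$, and $\psi_0$ commutes with $\mathbf P$ and $\mathbf Q$. So $\psi_0$ is scalar, and so is $\psi$, since the $\mathcal U(z)$ span $\bar B$.

In case (c) we prove more, for use in \S\ref{sec:unique}: we allow $\psi$ a double pole at one point that does not contribute to $\ell_{\rm tot}$. Thus $\psi=\psi_0+\wp\psi_1$, where $\wp$ is a function whose only pole is a double pole at that point. For a cluster with $\nu_l=1$, put $\vv=\vu_1$ if $l\in S$ and $\vv=z\vu_1$ otherwise. Then $\psi\vv\wedge\pi\vv\equiv0\pmod{z^{\ell_l}}$. We claim that these linear equations force $\psi\in\langle\pi,\wp\pi\rangle$. By semicontinuity we may take $\vv=\sum_{i=0}^{J-1}\wp^{2i}\ve_i$ at all these points, where $(\ve_i)$ is a general basis of $B$. Then $\psi\vv\wedge\pi\vv$ is a polynomial in $\wp$ of degree less than $4J$, so it vanishes. The entries of $\pi\vv$ have no common zero, so $\psi\vv=(\lambda_0+\lambda_1\wp)\pi\vv$ with constants $\lambda_i$. Separating even and odd powers of $\wp$ gives $\psi_i=\lambda_i\pi$, as claimed. Finally, $\wp\pi$ does not map $\cE$ into $\bar\cE$.
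\end{proof}

\subsection{Reduction to homomorphisms of general bundles}
Put $M=\sum m_l$, where $m_l=1$ for a free column, and $n=K-M$. Define
\[
F=\cE^*\otimes L,\qquad Y=\cE'\Big/\bigoplus_lC_l\otimes O_l,\qquad\Lambda_l=L\otimes O_l^{-1}.
\]
The inclusion $B_l\otimes O_l\subset\cE$ gives $\varphi_l:F\to\Lambda_l^{\oplus k_l}$. Put $G_l=\ker\varphi_l$ and $W_l=\Hom(O_l,G_l)$. For each $l$ we use the numbers
\begin{gather*}
d=\chi(O_l,\Lambda_l),\qquad f=\chi(O_l,F),\qquad\Gamma=\chi(F,\Lambda_l)=dJ-f,\\
D=\chi(O_l,Y),\qquad\eps=\chi(Y,\Lambda_l)=dn-D,\qquad\delta_l=f-k_ld .
\end{gather*}
If there are no free columns and $r=s+s_C$, then
\begin{equation}\label{numbers}
d=I-2,\qquad f=(I-1)J-r=t+d,\qquad\Gamma=r-J,\qquad D=s-K .
\end{equation}

We call the arrangement \emph{admissible} if $n\ge1$, the extension defining $Y$ is general, and, for every $l$, we have $\delta_l\ge0$, $k_l\le\Gamma$, and the extension given by $B_l\otimes O_l\subset\cE$ is general. By Lemma \ref{pairs}, $F$, $G_l$, and each $\varphi_l$ are then general. Since $L$ is general, $\Ext^1(O_l,G_l)=0$ and $\dim W_l=\delta_l$. If $k_l\le\Gamma$ for all $l$, there are no free columns, and Lemma \ref{general} applies to the set of all clusters, then Lemma \ref{pairs} shows that the $\varphi_l$ are even \emph{jointly} general. This implies the generality required for each single $l$.

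The space $\cN(\cE,\cE',V)$ consists of the maps $\cE'\to F$ that send each $C_l\otimes O_l$ into $G_l$. So there is an exact sequence
\begin{equation}\label{sequence}
0\to\Hom(Y,F)\to\cN(\cE,\cE',V)\to\bigoplus_lW_l^{\oplus m_l}\to\Ext^1(Y,F).
\end{equation}
The class of $\cE'$ consists of $m_l$ general linear forms on $\Hom(O_l,Y)$ for each $l$. The cokernel of the last map in \eqref{sequence} is dual to
\[
\Omega=\{\beta\in\Hom(F,Y):\text{ for each $l$, these $m_l$ forms vanish on }\beta W_l\}.
\]
Put $\zeta=\chi(F,Y)$ and $\Delta=\sum m_l\delta_l$. Then $\rho=\Delta-\zeta$ and $\dim\cN(\cE,\cE',V)=\rho+\dim\Omega$. By Lemma \ref{limit}, the system is regular as soon as
\begin{equation}\label{goal}
\dim\Omega\le\max(0,\zeta-\Delta).
\end{equation}
If $\zeta\le0$, then $\Hom(F,Y)=0$. In proving \eqref{goal} we may therefore assume that $\zeta=\hom(F,Y)>0$. Put $q_l(\beta)=\dim\beta W_l$. For fixed $\beta$, membership in $\Omega$ imposes $\sum m_lq_l(\beta)$ independent linear conditions on the class of $\cE'$.

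\section{Sufficient conditions for regularity}\label{sec:conditions}
When discussing one $l$ we drop the index, and we twist all sheaves so that $O_l=\cO$. Then $\Lambda$, $F$, $G$, $Y$ have degrees $d$, $f$, $\delta$, $D$.

\subsection{A condition on each cluster separately}
\begin{proposition}\label{condA}
Suppose that a system has an admissible arrangement in which every $l$ satisfies
\[
\eps d\ge D>0\qquad\text{and}\qquad\delta_l(D-\delta_l)d\ge\Gamma D .
\]
Then the system is regular.
\end{proposition}
\begin{proof}
We show that, for each $l$,
\begin{equation}\label{slope}
\dim\{\beta:q_l(\beta)=q\}\le\zeta q/\delta_l .
\end{equation}
This suffices. Indeed, if $\sum m_lq_l(\beta)=q$, then $q_l(\beta)/\delta_l\le q/\Delta$ for some $l$. Such $\beta$ contribute at most $\zeta q/\Delta-q$ to $\dim\Omega$, and \eqref{goal} follows.

(i) \emph{The count.} Put $\lambda=\zeta/\delta$. We may assume that $\beta\ne0$ and $q<\delta$. Let $\cK=\ker\beta$ and $U=(\cK\cap G)_+$, so that $\delta-q=h^0(U)$. Define $N$, $P$, $Q$ as in Lemma \ref{count}. Then $N$ is an extension of $\varphi(\cK)\subset\Lambda^{\oplus k}$ by a bundle with negative slopes.

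Put $j=\hom(\Lambda,F/U)$. Since $\eps>0$, we have $\Hom(\Lambda,P)=0$, so $j=\hom(\Lambda,N)$. The map $\varphi$ is injective on $\Hom(\Lambda,N)$. Hence $N=\Lambda^{\oplus j}\oplus N_1$ with $\Hom(\Lambda,N_1)=0$. The requirement $\varphi(U)=0$ imposes $k(\chi(U,\Lambda)-j)$ conditions on $\varphi$. Write
\[
[U]=x[G]+\omega[\cO],\quad[N]=u[\Lambda]+v[\cO],\quad\alpha=\chi(P,\Lambda),\quad g=\deg P,\quad y=k-u .
\]
Then $v\ge0$, $y\ge0$, and $g=(1-x)\delta+yd$. By \eqref{sections}, $q\ge(1-x)\delta-\omega$. Apply Lemma \ref{count} and subtract the conditions on $\varphi$. For general $\varphi$, the set of $\beta$ with these invariants has dimension at most $\lambda q+\Theta$, where
\[
\Theta=\eps(u-xk)-\omega(D-\delta-\lambda)-v(D-g)-u\alpha+j(k-j-vd).
\]
It remains to prove that $\Theta\le0$.

(ii) \emph{Constraints.} Put $\tau=\eps/D$, so that $\tau d\ge1$. Apply the semistability of $Y$ to $P$, and that of $F$ to $\cK$ and to the preimage of $\Lambda^{\oplus j}$ in $\cK$. This gives
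\begin{equation}\label{constraints}
g\le D,\qquad\alpha\ge\tau g,\qquad(u-xk)\Gamma\le(\omega+v)f,\qquad(j-xk)\Gamma\le\omega f .
\end{equation}
Moreover, $vd=\hom(N_1,\Lambda)\ge\rk\varphi(N_1)\ge\deg N_1/d=u-j$.

If $u<j$, replace $(u,v,\alpha,g)$ by $(j,\,0,\,\alpha+vd,\,g-(j-u)d)$. This preserves all the relations above. It increases $\Theta$ by $\chi(N_1,Q)$, which is nonnegative because $\deg N_1<0$. So we may assume that $u\ge j$. The last term of $\Theta$ is at most $jy$.

(iii) \emph{The inequality.} Put $\theta=\eps f/(\Gamma D)$. Since $d\zeta=\Gamma D-\eps f$, we have $0<\theta<1$. The second hypothesis is equivalent to $D-\delta-\lambda\ge\theta(D-\delta)$. If $u\le xk$, then $\Theta\le-u\tau yd+jy\le0$.

Let $u>xk$. By \eqref{constraints}, we can write $(u-xk)\Gamma/f=\omega_0+v_0$ with $\omega_0=\min(\omega,(u-xk)\Gamma/f)$ and $0\le v_0\le v$. Put $\xi=\omega_0f/\Gamma$. Then $\xi\le(1-x)k$ and $xk+\xi\ge j$. Also $\eps(u-xk)=\theta D(\omega_0+v_0)$. Therefore
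\begin{align*}
\Theta&\le\theta(\omega_0\delta+v_0g)-u\tau g+jy\\
&=-\tau\bigl[yd(xk+\xi)+x\delta\bigl((1-x)k-\xi\bigr)\bigr]+jy\le0 .
\end{align*}
This proves \eqref{slope}.
\end{proof}

\begin{example}\rm
For $10\times40\times60$ tensors, $222<R^*<223$. Write $222=26\cdot7+5\cdot8$ and $223=25\cdot7+6\cdot8$. In both cases take one cluster of type 2 with height $7$ and width $6$, and $25$ single columns of heights $7$ and $8$. The arrangements are admissible by Lemma \ref{general}(a). For $R=222$ we have $(d,\Gamma,D,\eps)=(8,182,162,70)$ and $\delta_l\in\{74,82\}$. For $R=223$ we have $(8,183,163,69)$ and $\delta_l\in\{73,81\}$. By Proposition \ref{condA} and Theorem \ref{MM}, the generic rank is $223$ and the CPD is generically unique for $R\le221$. Kruskal's theorem gives $R\le54$, and the bound $R\le R^*-K$ gives $R\le162$.
\end{example}

\subsection{Conditions for small $\delta_l$}
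If $\delta$ is small, $W=H^0(\ker\varphi)$ is a general, or nearly general, subspace of $H^0(F)$.

\begin{lemma}\label{Wgeneral}
In an admissible arrangement, let $0<\delta d<\Gamma$. On a dense open set of maps $\varphi$, the preimage under $\varphi\mapsto W$ of a subvariety of codimension $c$ in the Grassmannian has codimension at least $c-k\max(0,\,\delta d+k-\Gamma)$.
\end{lemma}
\begin{proof}
The hypothesis reads $\delta<d(J-k-\delta)$. By Lemma \ref{pairs}, $\bar G=G/(W\otimes\cO)$ is a general bundle of slope less than $d$. So $\hom(\bar G,\Lambda)=\Gamma-\delta d$. The sheaf $\bar F=F/(W\otimes\cO)$ is an extension of $\Lambda^{\oplus k}$ by $\bar G$ with general class. Hence the connecting map $\Hom(\bar G,\Lambda)\to\Ext^1(\Lambda^{\oplus k},\Lambda)=\CC^k$ has maximal rank, and $\hom(\bar F,\Lambda)=\max(k,\Gamma-\delta d)$. The fibre of $\varphi\mapsto W$ is open in $\Hom(\bar F,\Lambda)^k$. The space of all $\varphi$ has dimension $k\Gamma$, and the Grassmannian has dimension $\delta kd$. The bound follows.
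\end{proof}

\begin{proposition}\label{condB}
Suppose that a system has an admissible arrangement without free columns, that $D\ge1$, and that $\delta_l=0$ for all $l$, except possibly for one single column with $\delta d+k\le\Gamma$. Then the system is regular.
\end{proposition}
\begin{proof}
If every $\delta_l$ vanishes, then $\Delta=0$ and \eqref{goal} is trivial. Otherwise let $Y'$ be the extension of $Y$ by the line bundle $O_l$ of the exceptional column. It is semistable by Lemma \ref{pairs}, so one of $\Hom(Y',F)$ and $\Ext^1(Y',F)$ vanishes. Hence $\Hom(O_l,F)\to\Ext^1(Y,F)$ has maximal rank. By Lemma \ref{Wgeneral}, $W_l$ is a general subspace, so the last map of \eqref{sequence} has maximal rank too.
\end{proof}

Call a cluster \emph{short} if $\delta d\ge\Gamma$. Call it \emph{tall} if
\begin{equation}\label{tall}
\delta d+k\le\Gamma,\quad\text{equivalently}\quad\delta+k\le\frac{dJ}{d+1},
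\end{equation}
or if
\begin{equation}\label{tall2}
\delta d<\Gamma\quad\text{and}\quad k^2f\le\min\bigl(kd(\delta-1),\,\delta^2\bigr).
\end{equation}

\begin{proposition}\label{condC}
Suppose that a system has an admissible arrangement without free columns in which the $\varphi_l$ are jointly general. The system is regular in each of the following cases.
\begin{romannum}
\item Every cluster is tall or short, $m_l\le k_ld$ for the tall ones, and
\begin{equation}\label{margin}
\max_{l\ {\rm tall}}\frac{m_l\delta_l}{f}+\sum_{l\ {\rm short}}\frac{m_l\delta_ld}{\Gamma}\le D-f .
\end{equation}
\item We have $fd\ge\Gamma$, every cluster satisfies \eqref{tall}, and $m_l+\delta_l\le f\min(1,\eps/\Gamma)$ for all $l$.
\end{romannum}
\end{proposition}
\begin{proof}
We ignore the clusters with $\delta_l=0$. Fix $\beta\ne0$ with kernel $\cK$, and let $r_l$ be its rank on $\Hom(O_l,F)$.

Consider first a short cluster, and let $U=(\cK\cap G)_+$. By \eqref{sections} and $\delta d\ge\Gamma$, we have $h^0(U)\le\delta\chi(U,\Lambda)/\Gamma$. The sheaves $\cK_+/U$ and $\cK/\cK_+$ have slopes at most $d$. Hence
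\begin{equation}\label{shortbound}
\delta-q_l(\beta)\le\frac\delta\Gamma\chi(\cK_+,\Lambda)\le\frac\delta\Gamma\chi(\cK,\Lambda).
\end{equation}

For a tall cluster, let $c_l(q)$ be the codimension of the set of $\varphi_l$ with $q_l(\beta)=q$. The corresponding Schubert variety has codimension $(\delta-q)(r_l-q)$. If $0\le\sigma\le1$, $f_0\ge\delta$, $r_l\ge\sigma f_0$, and $q<\sigma\delta$, then
\[
(\delta-q)(r_l-q)\ge(\delta-q)\sigma(f_0-\delta)\ge(f_0-\delta)(\sigma\delta-q).
\]
Under \eqref{tall}, Lemma \ref{Wgeneral} therefore gives
\begin{equation}\label{tallbound}
m_lq+c_l(q)\ge m_l\delta_l\sigma\qquad\text{if }r_l\ge\sigma f_0\text{ and }m_l\le f_0-\delta_l .
\end{equation}
Under \eqref{tall2} this still holds for $f_0=f$ and $\sigma=r_l/f$. Indeed,
\[
(\delta-q)(r_l-q)=kd(\sigma\delta-q)+(\delta-q)(\sigma\delta-q)+kdq(1-\sigma).
\]
Let $q<\sigma\delta$. If $q=0$, the second term is at least $\delta^2/f$. If $q\ge1$, the third is at least $kd(\delta-1)/f$, because $f-r_l\ge\delta-q$. Either way this covers the loss of at most $k^2$ in Lemma \ref{Wgeneral}.

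The $\varphi_l$ and the class of $\cE'$ are independent parameters. So the part of $\Omega$ in a stratum of $\Hom(F,Y)$ has dimension at most that of the stratum minus the least value of $\sum_l(m_lq_l+c_l(q_l))$, where we put $c_l=0$ for short clusters.

(i) Write $[\cK_+]=x[F]+\omega[\cO]$. Apply Lemma \ref{count} with $U=\cK_+$; here $\chi(N,Q)\ge0$. The stratum has dimension at most $(1-x)\zeta-\omega(D-f)$, which is also true if $\cK_+=0$. By \eqref{sections}, $r_l=(1-x)f-i_l$ with $\sum i_l\le\omega$. Use \eqref{tallbound} with $f_0=f$ and $\sigma=r_l/f$, and \eqref{shortbound} with $\chi(\cK_+,\Lambda)=x\Gamma+\omega d$. By \eqref{margin}, the number to be subtracted is at least $(1-x)\Delta-\omega(D-f)$. This proves \eqref{goal}.

(ii) The slope of $P=\operatorname{im}\beta$ lies between those of $F$ and $Y$, so $[P]=\sigma_1[F]+\sigma_2[Y]$ with $\sigma_i\ge0$. Put $\sigma=\min(1,\sigma_1+\sigma_2)$. By Lemma \ref{count} with $U=\cK$, the stratum has dimension at most $\sigma\zeta$. The proof of \eqref{shortbound}, with $G=F$, gives $r_l\ge f\chi(P,\Lambda)/\Gamma\ge\sigma f\min(1,\eps/\Gamma)$. By \eqref{tallbound}, the number to be subtracted is at least $\sigma\Delta$.
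\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Suppose that there is a sequence of defective quadruples with $J\to\infty$ satisfying neither (D1) nor (D2). We pass to subsequences freely, and all asymptotic notation refers to the sequence. We use \eqref{wt} and \eqref{numbers} with $r=s=R$. By Lemma \ref{slices}, $D\ge1$ and $t\ge1$. The slack is
\begin{equation}\label{slack}
\rho=IJK-Re=Kw-R(I+J-2)=Rt-Dw .
\end{equation}
If $\rho\ge0$, increase $R$ and then decrease $K$ for as long as $\rho\ge0$ and $K\ge J$. If $\rho<0$, decrease $R$ and then increase $K$ for as long as $\rho\le0$. The quadruple remains defective, and \eqref{slack} shows that still $D\ge1$ and $t\ge1$. By Theorem \ref{classical}(i) we do not arrive at (D2). So we may assume that
\begin{equation}\label{tight}
|\rho|<e,\qquad\text{and}\qquad|\rho|<w\ \text{ if }K>J .
\end{equation}
In particular $|R-R^*|<1$ and $|\rho|/K<3$. For every $k$ we have the identity
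\begin{equation}\label{identity}
D-(f-kd)=(K-J)\frac DK+d\Bigl(k-\frac RK\Bigr)-\frac\rho K .
\end{equation}
In each of four cases we show that the system is eventually regular.

\subsection{The case $I=3$}
If $K=J$, then by Theorem \ref{classical}(i) only odd $J$ and $R=(3J-3)/2$ remain. Here $\rho>0$, and it is enough to treat the perfect format $3\times(J-1)\times J$ with the same $R$. So let $K>J$.

We have $R^*=3J/2$ for $K=J+1$, and $R^*\ge(3J+1)/2$ for $K\ge J+2$. Hence $R\ge3J/2$, except when $K=J+1$ and $R=(3J-1)/2$. In that case $\rho=K$, and we add one space $\va\otimes\vb\otimes C$ to the system. Now $r\ge3J/2$, $d=1$, and $k:=f=2J-r$ satisfies $2\le k\le J/2\le\Gamma$.

Write $R=mk+k'$ with $0\le k'<k$; then $m\ge3$. We use total width $m$ at height $k$, where $\delta=0$. If $k'>0$ we add a single column of height $k'$, for which $\delta d+k'=f\le\Gamma$. By Proposition \ref{condB}, only admissibility has to be checked. Note that $M\le\lceil R/2\rceil<J<K$.

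If $k=o(J)$, use $m$ single columns. For $\cE$, Lemma \ref{general}(b) applies to each $S=\{l\}$, since $m-J/k\to\infty$. For $\cE'$, part (a) applies, because $R-M=n+D$.

If $k/J$ has a positive limit, use one cluster of type 2 and width $m=O(1)$. For $\cE$, part (a) applies to the set of all clusters, since $R>J$. For $\cE'$, part (b) applies provided that $mk-K\to\infty$. If $K-J$ is bounded, then $k=J/2+O(1)$ and $m\ge3$, so this holds. Otherwise $mk-K\ge D-f$. By \eqref{identity}, $D\ge f-O(1)$, so $D/K$ is bounded away from zero, and then \eqref{identity} gives $D-f\to\infty$.

\subsection{The case $t<d$}
Here $t\le J-3$. We keep $J$ and $t$ fixed, let $I'$ run from $t+2$ to $I$, and put $r'=(I'-1)(J-1)+1-t$ and $w'=I'+J-2+t$.

\emph{Claim.} For $1\le D'\le t$ and $s\le r'$, the map $\Phi':\bigoplus_{j\le s}\cW'_j\to\CC^{D'}\otimes\cW'$ of \eqref{gale}, formed with $I'$, $J$, and $r'$, has maximal rank.

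The claim settles this case. Indeed, $w<2(I+J-2)$ and $R>3J-6$, so $K>J$ by \eqref{slack}, and $|\rho|<w$. Write $D=jt+D'$ with $1\le D'\le t$, and $R=jw+s$. Then $st=D'w+\rho>0$. Choose the $\vg_i$ so that $\Phi$ is the direct sum of $j$ square maps with parameters $(t,w)$ and one map with parameters $(D',s)$. Then $\Phi$ has maximal rank, and Lemma \ref{slices} applies.

To prove the claim it suffices to treat $s=\lfloor D'w'/t\rfloor$ and $s=\lceil D'w'/t\rceil$. Then $3D'\le s\le w'$. We use induction on $I'$.

Let $I'=t+2$, and consider the system $(I',J,s-D';s,0,r'-s)$. Its numbers are $d=t$, $f=2t$, and $\Gamma=t(J-2)$. Use single columns of height $2$, for which $\delta=0$. If $s$ is odd, add one of height $1$, for which $\delta d+1=t^2+1\le\Gamma$. Since $r'\ge2J-2$, Lemma \ref{general}(b) with $k=2$ applies to $\cE$ for each $S=\{l\}$. If $n=\lfloor s/2\rfloor-D'\ge1$, then part (a) applies to $\cE'$, and Proposition \ref{condB} gives the claim. The only other possibility is $(D',s)=(1,3)$. Then $Y$ is a torsion sheaf of length $1$ and $Y'$ is a line bundle, and the proof of Proposition \ref{condB} applies unchanged.

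Now pass from $I'$ to $I'+1$, with $A=A'\oplus\CC\va_0$. We have $s\le w'+1\le r'$. Take $r'$ general pairs in $A'\times B$, among them the first $s$. As the remaining $J-1$ pairs take $(\va_0+\va_i',\ve_i)$, $i<J$, where $\va_i'\in A'$ and $\ve_1,\dots,\ve_J$ is a basis of $B$. Restriction to $A'\times B$ and evaluation at $(\va_0,\ve_J)$ identify $\cW$ with $\cW'\oplus\CC$. If $\vb_j=\sum_iy_{ij}\ve_i$ with $y_{Jj}\ne0$, then $\cW_j$ is the graph over $\cW_j'$ of
\[
\psi\mapsto\sum_{i<J}\frac{y_{ij}}{y_{Jj}}\,\psi(\va_i',\ve_i).
\]
If $\Phi'$ is injective, so is $\Phi$. Otherwise $\Phi'$ is onto, with kernel $\Xi$, and we need the induced map $\Xi\to\CC^{D'}$ to have rank $h=\min(D',\dim\Xi)$.

Take $\ve_i=\vb_i-\ve_{J-1}-\tau\ve_J$ for $i\le h$, the other $\ve_i$ general, and $\va_i'=0$ for $i>h$. As $\tau\to0$, the induced map multiplied by $-\tau$ tends to
\begin{equation}\label{rado}
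(\psi_j)\mapsto\sum_{i\le h}\psi_i(\va_i',\ve_{J-1})\,\vg_i .
\end{equation}
Every linear form on $\cW_i'$ has the form $\psi\mapsto\psi(\va',\ve_{J-1})$. Indeed, the elements of $\cW'_i$ with $\psi(\cdot,\ve_{J-1})=0$ form a space of dimension $\max(0,t-I'+1)=0$. By symmetry, the rank of the projection of $\Xi$ to $i$ of the summands $\cW_j'$ depends only on $i$. It is a concave function of $i$, so it is at least $\min(i,\dim\Xi)$. By Rado's theorem on independent transversals, there are linear forms on $\cW_1',\dots,\cW_h'$, one on each, that are independent on $\Xi$. For the corresponding $\va_i'$, the map \eqref{rado} has rank $h$. The claim is proved.

\subsection{The case $I\ge4$, $t\ge d$, with $R/K$ bounded}
By \eqref{slack}, $w=O(J)$, so $f\le cJ$ for a constant $c$. Put $\kappa=\lfloor f/d\rfloor\ge2$. This is the largest height with $\delta\ge0$.

(a) \emph{Suppose that $\kappa/J$ has a positive limit.} Then $I$ is bounded. Since $K\ge J$, we have $R\ge IJ/2-O(1)$ and $\kappa\le J/2+O(1)$. Put $M=\max(I+1,\lceil R/\kappa\rceil)=O(1)$. Use a cluster of type 2 with width $M-1$ and height $k=\lceil R/M\rceil$, and a single column of height $k'=R-(M-1)k=k-O(1)$. Then
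\[
\frac{I}{I+1}\,\kappa-O(1)\le k\le\kappa,\qquad(2I-1)k\le R+f+O(1)=(I-1)J+O(1).
\]
Thus $k+k'<J$, and Lemma \ref{general}(a) applies to $\cE$ with both clusters in $S$. By \eqref{identity}, $D\ge f-O(1)$. So $(M-1)k-K=D-k'\to\infty$, and part (b) applies to $\cE'$. Both clusters satisfy \eqref{tall}, because
\[
f-(d-1)k\le\frac{2d+2}{d+3}\,\kappa+O(1)\le\frac{d+1}{d+3}\,J+O(1)
\]
and $(d+1)^2<d(d+3)$ for $d\ge2$.

If $D-f\ge M$, Proposition \ref{condC}(i) applies. Otherwise \eqref{identity} gives $K-J=O(1)$. Then $f$, $\Gamma$, and $\eps$ all equal $dJ/2+O(1)$, and Proposition \ref{condC}(ii) applies.

(b) \emph{Suppose that $\kappa=o(J)$.} If $K=J$, then $I$ would be bounded and $\kappa\sim J/2$. So $K>J$ and $|\rho|<w$. Put $M=\lceil R/\kappa\rceil$ and $j=\lceil4c\rceil$. Distribute total width $M-j$ over $\lceil(M-j)/(\kappa d)\rceil$ clusters of type 1, of height $\kappa$ and width at most $\kappa d$. We call them the main clusters. Put the remaining terms in $j$ single columns of nearly equal heights. These heights lie between $\kappa-\lceil(\kappa-1)/j\rceil$ and $\kappa$, so every $\delta_l$ is at most $2d+J/4$.

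The sum of all heights is at most $R/(\kappa d)+o(J)\le(3/4+o(1))J$. Let $S$ be the set of all clusters. Then $\kappa\sum\ell_l-\bar J=\Gamma\ge7\kappa$, so Lemma \ref{general}(b) applies to $\cE$. By \eqref{slack},
\[
K-\frac R\kappa>\frac{R\bigl((\kappa-1)J-d+1\bigr)}{\kappa w}-1\longrightarrow\infty .
\]
So $n\ge1$, and part (a) applies to $\cE'$.

If $J/d\to\infty$, every cluster satisfies \eqref{tall}. If $J/d$ is bounded, so is $\kappa$. A cluster that is not short and violates \eqref{tall} then has $\delta\sim J$, so it satisfies \eqref{tall2}. Thus every cluster is tall or short.

It remains to check \eqref{margin}. Its first term is at most $d-1$, and $D>Rt/w-1$.

If $I$ is bounded, there are no short clusters and $R/w\to d+1$. Then $D-f>(d-o(1))t-d-1$. Since $t\ge d\ge2$ and $D-f$ is an integer, $D-f\ge d-1$.

If $I\to\infty$, then $R/w\to\infty$. So $D-f\sim Rt/w$ and $d=o(D-f)$. Short single columns contribute $O(1)$ to \eqref{margin}. The main clusters have $\delta\le d-1$ and $\Gamma=d(J-\kappa)-\delta$. They can therefore be short only if $\kappa\ge3$ and $\delta\sim d\sim J$. In that case they contribute $(1+o(1))R/\kappa$, whereas $D-f\sim\kappa R/(\kappa+2)$. Hence \eqref{margin} holds, and Proposition \ref{condC}(i) applies.

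\subsection{The case $R/K\to\infty$}\label{sec:bulk}
Now $I\to\infty$ and $f/J\to\infty$, and
\[
\Gamma\sim D\sim\frac{IJK}e,\qquad\frac fd\sim\frac{J(I+J)}e,\qquad
M^*:=\Bigl\lfloor K-\frac{D(d+1)}{d^2}\Bigr\rfloor\sim\frac{K(I+K)}e .
\]
We use Proposition \ref{condA}. Its first condition is $M\le M^*$. Since $\Gamma<dJ$, its second condition holds if $2J\le\delta_l\le D-2J$. By \eqref{identity}, it is enough that all heights satisfy
\begin{equation}\label{range}
\frac RK+\frac{3J}d\le k_l\le\frac{f-2J}d .
\end{equation}
Each arrangement below has one cluster of type 2 with $\ell\ge4J$ and width at most $n$. It has single columns with $\sum(k_l-1)\ge4K$. The height of any cluster plus any other height is at most $J$. So the arrangement is admissible by Lemma \ref{general}(c).

(a) \emph{Suppose that $I/K$ has a limit less than $1$.} Put
\[
M=\min\bigl(M^*,\ \lfloor R/(R/K+3J/d+1)\rfloor\bigr)
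\]
and divide $R$ into $M$ nearly equal heights. They satisfy the lower bound in \eqref{range}, and they are at most $(1+o(1))IJ/(I+K)+4J/d$. This is less than $J/2$. It is also at most $(3/4+o(1))f/d$, because $Ie\le\frac34(I+J)(I+K)$. So the upper bound in \eqref{range} holds. Choose $\lceil4J/k\rceil+1$ parts of the same height $k$ for the cluster of type 2; this number is $o(M)$ and $o(n)$. Use single columns for the others.

(b) \emph{Suppose that $I/K\to1$ and $\gamma:=J+K-2I-2\ge1$.} Then $\gamma=o(I)$, and
\[
M^*=\tfrac23K+O(\gamma),\qquad f/d=\tfrac23J+O(\gamma),\qquad\tfrac13JK-R\sim I\gamma/9 .
\]
Take $M=M^*$. Give the cluster of type 2 width $n$ and height $k=\lfloor2J/3\rfloor-c\gamma$, where $c$ is a large fixed integer. Divide the other terms evenly among $M-n$ single columns. We have
\[
nk+(M-n)(J-k)=\tfrac13JK-3\bigl(k-\tfrac23J\bigr)\bigl(M-\tfrac23K\bigr)=\tfrac13JK+O(\gamma^2).
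\]
So the single columns have average height $J-k-(1/3+o(1))\gamma$. Their heights lie between $J/3+(c-2)\gamma$ and $J-k$. For large $c$, all heights satisfy \eqref{range}.

(c) \emph{Suppose that $\gamma\le0$.} By Theorem \ref{classical}(ii), the format is $(J,J,J+1)$, $(J,J,J+2)$, or $(J-1,J,J)$. Put $s_0=3J+1$, $3J$, or $3J$, respectively. The system $(I,J,9;s_0,0,R-s_0)$ has slack $\rho_0=9w-s_0(I+J-2)$. A direct computation gives, respectively,
\[
9\rho=(3J-1)\rho_0-(2J-2),\qquad9\rho=3J\rho_0,\qquad9\rho=(3J-3)\rho_0 .
\]
In each case $\rho\rho_0\ge0$ and $9|\rho|\ge J|\rho_0|$. Put $j=\lfloor J/36\rfloor$ and apply Lemma \ref{split} with three parts $(K_i,s_i)=(9j,js_0)$ and a fourth part containing the rest. The four slacks are all nonnegative or all nonpositive.

Exchange the first and third modes. Each of the four systems then has first dimension $\sim J/4$, other dimensions $J+O(1)$, $s\sim J^2/12$, $s_A\sim J^2/4$, and $s_C=0$. Use clusters of heights $\sim0.35J$, namely one of type 2 and width $13$ and otherwise single columns. Use free columns of heights $\sim0.64J$. Then $M<0.63J$. Both for clusters and for free columns,
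\[
d\sim\frac J4,\quad\Gamma\sim D\sim\frac{J^2}{12},\quad
\delta_l\sim\frac{J^2}4\Bigl(\frac23-\frac{k_l}J\Bigr),\quad
\eps\sim\frac{J^2}4\Bigl(\frac23-\frac MJ\Bigr).
\]
So $\delta_l$, $D-\delta_l$, and $\eps$ are positive and of order $J^2$, and Proposition \ref{condA} applies.

All cases lead to a contradiction, and Theorem \ref{main} is proved.

\section{Generic uniqueness}\label{sec:unique}
{\em Proof of Corollary \ref{unique}.}
Case (D1) does not occur in a balanced format, so (i) follows from Theorem \ref{main}. In case (D2) the number of terms exceeds $R^*$. Hence $(I,J,K;R+1)$ is not defective for $R+1\le R^*$, and Theorem \ref{MM} gives (ii) over $\CC$. The exceptional factor vectors lie in a proper algebraic subset, whose real points have measure zero.\qquad\endproof

For Theorem \ref{perfect} we insert a small nonunique decomposition into a large one. Call $R$ terms \emph{special} if $\va_1,\dots,\va_5$ lie in a $3$-dimensional space $A'$ and $\vc_1,\dots,\vc_5$ lie in a $3$-dimensional space $C'$. Special $R$-tuples form an irreducible family.

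\begin{lemma}\label{special}
There is a constant $C_0$ such that, in a perfect format with $K\le IJ/C_0$, the tangent spaces at a general special $R^*$-tuple are independent.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $R=R^*$ and $R/K\to\infty$. Large cubic formats are not perfect, so one of the arrangements of \S\ref{sec:bulk} is available. We modify one of its single columns, of height $k\to\infty$, at a point $p$. Let $\vc$ span its space $C_l$, let $\vc',\vc''\in C$ be general, and replace $\cE'$ at $p$ by
\begin{equation}\label{modified}
\widehat C+\cO\,z^{-(k-5)}\vu'+\cO\,z^{-2}\vc'+\cO\,z^{-2}\vc'' .
\end{equation}

We first show that this is a limit of special tuples. Let $\va_{(0)}+z\va_{(1)}+z^2\va_{(2)}$ be the Taylor polynomial of the curve at $p$. Let $A'$ be the span of its coefficients, and put $C'=\langle\vc,\vc',\vc''\rangle$ and $B'=\langle\vb_1,\dots,\vb_5\rangle$. By Lemma \ref{slices}, five general tangent spaces fill a $3\times3\times5$ format. So for general $\va_i\in A'$ and $\vc_i\in C'$, the sum of the five tangent spaces is
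\begin{equation}\label{five}
A'\otimes B'\otimes C'+\sum_iA\otimes\vb_i\otimes\vc_i+\sum_i\va_i\otimes\vb_i\otimes C+\Pi\otimes B,
\end{equation}
where $\Pi=\langle\va_i\otimes\vc_i\rangle$. Specialize $(\va_i,\vc_i)$ to five points of the curve
\[
z\mapsto\bigl(\va_{(0)}+z\va_{(1)}+z^2\va_{(2)},\ \vc+\lambda z\vc'+\lambda^2z^3\vc''\bigr).
\]
Let them tend to $z=0$, and then let $\lambda\to\infty$. The space $\Pi$ tends to $\va_{(0)}\otimes C'+\va_{(1)}\otimes\langle\vc',\vc''\rangle$. With these limits substituted, the annihilator of \eqref{five} is $\cN(\cE,\cE',V)$ for
\[
\cE=B\otimes\cO+z^{-1}B',\qquad\cE'=\widehat C+\cO z^{-2}\vc'+\cO z^{-2}\vc'',\qquad V=B'\otimes\vc .
\]
Add $k-5$ terms at points near $p$, whose third vectors are the values of $z\vu'$ there, and let these points tend to $p$. The limit is the modified column.

The modified arrangement is admissible. Indeed, $\cE$ and $V$ are unchanged, and the lattice \eqref{modified} keeps its form under the automorphisms in the proof of Lemma \ref{general} that are congruent to the identity modulo $z^2$. So the map $\psi$ in that proof has at most a double pole at $p$, which was allowed for in case (c). The numerical conditions of Proposition \ref{condA} are unchanged, and its proof gives $\cN(\cE,\cE',V)=0$.

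In \S\ref{sec:bulk}(c) we make the modification in one of the four systems. In the other three, the five terms appear as spaces $A\otimes\vb_i\otimes\vc_i$ with $\vc_i\in C'$, and we specialize them into one free column.
\end{proof}

{\em Proof of Theorem \ref{perfect}.}
Enlarging $C_0$, we may assume that the format is balanced and $J\ge J_0$. By Lemma \ref{special}, summation of $R^*$ rank-$1$ terms is a local isomorphism at a general special tuple $\mathbf x$. In particular the generic rank is $R^*$.

The Segre variety $\mathbb P(A')\times\mathbb P(C')$ has codimension $4$ and degree $6$. So the span of the five matrices $\va_i\otimes\vc_i$ contains a sixth rank-$1$ matrix $\va\otimes\vc=\sum_{i\le5}\lambda_i\va_i\otimes\vc_i$, and we may assume that $\lambda_1=1$. Then
\[
\sum_{i=1}^5\va_i\otimes\vb_i\otimes\vc_i=\va\otimes\vb_1\otimes\vc+\sum_{i=2}^5\va_i\otimes(\vb_i-\lambda_i\vb_1)\otimes\vc_i .
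\]
This gives a tuple $\mathbf x'$ with the same sum as $\mathbf x$ and a different set of terms. The sum of any tuple near $\mathbf x'$ has a second decomposition near $\mathbf x$. Hence the generically finite summation map on unordered tuples has degree at least $2$. Uniqueness for $R<R^*$ is Corollary \ref{unique}(ii).\qquad\endproof

\section{Conclusion}
Outside finitely many formats, the parameter count gives the dimension of the set of third-order tensors of each rank, except in the two known families (D1) and (D2). This determines the generic rank, and in balanced formats it gives generic uniqueness up to $R^*-1$. For perfect formats with $K\le IJ/C_0$ the range of generic uniqueness is determined exactly.

Three questions remain open: the finitely many formats with $J<J_0$, uniqueness at rank $\lfloor R^*\rfloor$ in formats that are not perfect, and nonuniqueness at rank $R^*$ in the remaining perfect formats. The hypotheses of Propositions \ref{condA}, \ref{condB}, and \ref{condC} are explicit inequalities, so they can also be tested on individual small formats.

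\end{document}
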